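\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\hRic}{\widehat{\Ric}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\by}{\mathbf{y}}
\allowdisplaybreaks

\title[An inverse problem for the Einstein--Euler equations]{An inverse problem for the Einstein--Euler equations and for unknown matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study an inverse problem for a self-gravitating perfect fluid. An observer applies small mechanical stresses near a world line and records the metric there. We prove that these data determine the space-time up to isometry, and the velocity, density and pressure of the fluid, in the whole region that light can reach from the world line and return from. The equation of state is unknown, and there is no hypothesis on vorticity, cut points or linearization stability. The metric is in fact determined without knowing which matter fills the space-time: the result holds for two different matter laws, continuum or kinetic, provided they are symmetric hyperbolic with speeds below that of light.
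\end{abstract}
\maketitle

\section{Introduction}

Consider a perfect fluid that moves in its own gravitational field on a four-dimensional manifold $M$, and to which a stress $S$ is applied:
\begin{align}
\Ein(\tilde g)&=\tilde T+S,\label{ein}\\
\dv_{\tilde g}\tilde T&=-\dv_{\tilde g}S,\label{euler}\\
\tilde T&=(\tilde\rho+p(\tilde\rho))\,\tilde u^\flat\otimes\tilde u^\flat+p(\tilde\rho)\,\tilde g.\label{stress}
\end{align}
The unknowns are a metric $\tilde g$ of signature $(-,+,+,+)$, the energy density $\tilde\rho$, and the future-pointing unit velocity $\tilde u$. The equation of state $p$ is a smooth function on an open interval with
\begin{equation}\label{eos}
\rho+p(\rho)>0,\qquad 0<p'(\rho)<1.
\end{equation}
A cosmological constant can be absorbed into $\rho$ and $p$. Equation \eqref{euler} is the relativistic Euler system with body force $-\dv S$. Because the fluid takes up this force, the Bianchi identity places no restriction on $S$.

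Letters without a tilde denote the background: a smooth solution $(g,\rho,u)$ with $S=0$ such that $(M,g)$ is globally hyperbolic. We ask whether the response to small stresses, applied and observed near one world line, determines the background.

\subsection{Lorentzian structure}
We write $\ll$ and $\le$ for the chronological and causal relations of $g$, and $I^\pm$, $J^\pm$ for the corresponding futures and pasts. We put $I(x,z)=I^+(x)\cap I^-(z)$ and $J(x,z)=J^+(x)\cap J^-(z)$.

Let $\mu:[0,\ell]\to M$ be a smooth future-pointing time-like curve parametrized by proper time, for instance a particle trajectory. Fix an orthonormal frame $E_0=\dot\mu,E_1,E_2,E_3$ along $\mu$, and write $\nabla_{\dot\mu}E_a=\omega_a^b(s)E_b$. The Fermi chart and the observation set are
\[
\Psi(s,\by)=\exp_{\mu(s)}\Big(\sum_{a=1}^3 y^aE_a(s)\Big),\qquad \mathcal V=(0,\ell)\times\{|\by|<r\},\qquad V=\Psi(\mathcal V).
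\]
Fix $0<s_-<s_+<\ell$ and let $z_\pm=\mu(s_\pm)$. The set to be recovered is the diamond
\[
D=I(z_-,z_+).
\]
Put $\mu_\by(s)=\Psi(s,\by)$. The radius $r>0$ may be arbitrarily small. We take it so small that $\Psi$ is a chart near $\overline{\mathcal V}$, that $\partial_s$ and $\dd s$ are time-like on $\overline V$, and that
\begin{equation}\label{tube}
\mu_\by(0)\ll z_-,\qquad z_+\ll\mu_\by(\ell)\qquad\text{for }|\by|\le r.
\end{equation}

A \emph{box} is a set $I(\mu(s-\delta),\mu(s+\delta))$ with $s\in[s_-,s_+]$. Here $\delta>0$ is fixed, and so small that all boxes have closure in $V$. A smooth symmetric tensor $S$ is an \emph{admissible source} if it has compact support in one box and
\[
S(\partial_s,\cdot)=0,\qquad \tr_gS=0.
\]
Thus the observer applies only a shear stress, and inserts no energy or momentum density.

\subsection{Slow matter}
The proof uses little about the fluid, and we isolate what it does use. Let $\mathcal P\to M$ be a fiber bundle with closed fibers and a smooth fiber density $\dd v$, or a finite disjoint union of such bundles. The fibers are points for a continuum, and momentum spaces for kinetic matter. The state of the matter is a section $\tilde w$ of a Euclidean vector bundle over $\mathcal P$.

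\begin{definition}\label{def:slow}
A \emph{slow matter law} consists of equations which, in local coordinates $(x,v)$, read
\begin{equation}\label{matter}
A^a\partial_{x^a}\tilde w+B^c\partial_{v^c}\tilde w=C+C'\dv_{\tilde g}S,\qquad \tilde T(x)=\int_{\mathcal P_x}\Theta\,\dd v .
\end{equation}
The coefficients are smooth functions of $(x,v,\tilde g,\tilde w)$, defined near a background $(g,w)$. In addition, $B^c$ and $C$ may depend affinely on the first derivatives of $\tilde g$. We require:
\begin{enumerate}
\item[(M1)] The matrices $A^a$, $B^c$ are symmetric. At the background, $A(\xi)=A^a\xi_a$ is positive definite for every causal covector $\xi$ that is positive on future-pointing time-like vectors.
\item[(M2)] Solutions near the background satisfy \eqref{euler}.
\end{enumerate}
A \emph{background} is a smooth globally hyperbolic solution of \eqref{ein} and \eqref{matter} with $S=0$.
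\end{definition}

Null covectors are included in (M1). This says that signals in the matter are strictly slower than light.

\emph{Perfect fluids.} We use the symmetrization of \cite{RS}. Let $\theta(\rho)=\exp\int^\rho p'/(\rho+p)$, and take $w=u^\flat/\theta$ as the unknown. With $\Pi=g^{-1}+u\otimes u$, a variation of $w$ gives $\delta u=\theta\,\Pi\,\delta w$ and $\delta p=\theta(\rho+p)\,\delta w(u)$. Hence
\[
\frac{\partial T^{ab}}{\partial w_c}=\theta(\rho+p)\Big(\Pi^{ab}u^c+\Pi^{ac}u^b+\Pi^{bc}u^a+\frac{u^au^bu^c}{p'}\Big),
\]
so \eqref{euler} has the form \eqref{matter}. If $\xi=(\tau,\xi')$ in the rest frame of the fluid, then
\[
A(\xi)=\theta(\rho+p)\begin{pmatrix}\tau/p'&\xi'^T\\ \xi'&\tau I\end{pmatrix}.
\]
This matrix is positive definite for $\tau>\sqrt{p'}\,|\xi'|$, and (M1) follows from \eqref{eos}. Further fluids, coupled only through gravity, can be added with $C'=0$.

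\emph{Collisionless particles.} Given a future-pointing unit field $u$, parametrize the unit mass shell of $\tilde g$ by
\[
\pi=(g^{-1}\tilde g)^{-1/2}(\langle v\rangle u+v),\qquad v\perp u,\quad \langle v\rangle=\sqrt{1+|v|^2}.
\]
The Vlasov equation is then a scalar equation \eqref{matter} with $A^a=\pi^a$ and $\Theta=\tilde w\,\pi^\flat\otimes\pi^\flat/\langle v\rangle$. If the momenta in $\supp w$ are locally bounded, we can alter the coefficients for large $v$ and compactify the fibers without affecting small perturbations. Such particles can be added to a fluid with $C'=0$. They can also take up the force themselves if they are present at every point of $\overline V$: over $V$, choose $C'$ supported in $\{w>0\}$ with $\int\pi^aC'^b\,\dd v/\langle v\rangle=-\tilde g^{ab}$. In that case $D$ may contain vacuum regions.

\subsection{Well-posedness with small sources}
We use the wave gauge relative to $g$. Put $H_a=\tilde g_{ab}\tilde g^{cd}(\tilde\Gamma^b_{cd}-\Gamma^b_{cd})$. The reduced Ricci tensor is
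\begin{equation}\label{redric}
\hRic(\tilde g)_{ab}:=\Ric(\tilde g)_{ab}-\tilde\nabla_{(a}H_{b)}
=-\tfrac12\tilde g^{cd}\nabla_c\nabla_d\tilde g_{ab}+Q_{ab}(\tilde g,\nabla\tilde g)+R_{ab}(x,\tilde g).
\end{equation}
Here $Q$ is a universal expression that is quadratic in $\nabla\tilde g$, and $R$ is linear in the curvature of $g$; see \cite{CB}. The reduced system consists of \eqref{matter} and
\begin{equation}\label{reduced}
\hRic(\tilde g)=\tilde T+S-\tfrac12\tr_{\tilde g}(\tilde T+S)\,\tilde g .
\end{equation}
Choose a smooth Cauchy temporal function $t$ \cite{BS} and a number $t_1>\max_{\overline V}t$. The set $\mathcal K=J^+(\overline V)\cap\{t\le t_1\}$ is compact.

\begin{proposition}\label{wp}
There is an $m$ such that, for admissible $S$ small in $C^m$, the reduced system has a unique smooth solution on $\{t\le t_1\}$ that is close to the background and equals it before $\supp S$. This solution satisfies \eqref{ein}, and it depends smoothly on any finite number of parameters in $S$.
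\end{proposition}
\begin{proof}
With $\tilde g$ and $\nabla\tilde g$ as unknowns, \eqref{reduced} is a first order symmetric hyperbolic system on $M$, in which the matter enters only through a fiber integral. Equation \eqref{matter} is symmetric hyperbolic on $\mathcal P$, with coefficients depending on the unknowns but not on their derivatives. Fiber integration is bounded on every Sobolev space, and the terms $B^c\partial_{v^c}$ produce no boundary terms. By (M1), the energy flux through space-like and null hypersurfaces of $M$ has the right sign. So the usual energy estimates hold, in the same domains as for the wave equation. Since $\mathcal K$ is compact, the standard iteration gives existence up to $t_1$ for small $S$, uniqueness, smoothness and smooth dependence; see \cite[Chapter 16]{Tay}, and \cite{Rin} for kinetic matter. By (M2) and the Bianchi identity, $H$ solves a homogeneous linear wave equation with zero data. Hence $H=0$, and \eqref{ein} holds.
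\end{proof}

Starting from the frame $E_a(0)$ at $\mu(0)$, solve $\tilde\nabla_{\tilde E_0}\tilde E_a=\omega_a^b(s)\tilde E_b$, where $\tilde E_0$ is the velocity of the perturbed world line. Let $\tilde\Psi$ be the Fermi chart of $\tilde g$ along this world line. The source-to-solution map is
\[
L_VS=\tilde\Psi^*\tilde g\in C^\infty(\mathcal V).
\]
Only the metric is recorded, and it is recorded in coordinates that the observer can construct. Boxes are causally convex, so while the source acts the wave gauge refers only to $g|_V$.

\subsection{Main results and literature review}
Take two backgrounds, labeled $k=1,2$, with the same $\ell$, $r$ and $s_\pm$. If $L_V^{(1)}0=L_V^{(2)}0$, the Fermi charts identify the two sets $V$ isometrically. For small $\delta$ they also identify the boxes and the admissible sources. We write $L_V^{(1)}=L_V^{(2)}$ if, in addition, the two maps agree on all sufficiently small admissible sources.

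\begin{theorem}\label{thm:fluid}
Let $(M^{(k)},g^{(k)},\rho^{(k)},u^{(k)})$, $k=1,2$, be smooth globally hyperbolic solutions of the Einstein--Euler equations, with equations of state $p^{(k)}$ satisfying \eqref{eos}. If $L_V^{(1)}=L_V^{(2)}$, there is a diffeomorphism $\Phi:D^{(1)}\to D^{(2)}$, equal to the identity near $\mu((s_-,s_+))$, such that
\[
\Phi^*g^{(2)}=g^{(1)},\qquad \Phi_*u^{(1)}=u^{(2)},\qquad \rho^{(2)}\circ\Phi=\rho^{(1)}.
\]
Moreover $p^{(1)}=p^{(2)}$ on $\rho^{(1)}(D^{(1)})$.
\end{theorem}

This follows from a result in which the matter law itself is unknown.

\begin{theorem}\label{thm:matter}
Let $(M^{(k)},g^{(k)},w^{(k)})$, $k=1,2$, be backgrounds for two slow matter laws, which may differ. If $L_V^{(1)}=L_V^{(2)}$, there is a diffeomorphism $\Phi:D^{(1)}\to D^{(2)}$, equal to the identity near $\mu((s_-,s_+))$, such that $\Phi^*g^{(2)}=g^{(1)}$ and $\Phi^*T^{(2)}=T^{(1)}$.
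\end{theorem}

Uhlmann, Yi and Zhai \cite{UYZ} posed the corresponding problem for the non-relativistic polytropic Euler equations. They recover the flow in the acoustic diamond, assuming that the vorticity does not vanish and that there are no cut points. Theorem \ref{thm:fluid} treats the self-gravitating fluid, for which the space-time is also unknown. It needs neither assumption, and it reaches the larger diamond bounded by light cones.

The use of nonlinear interactions to recover a Lorentzian manifold is due to Kurylev, Lassas and Uhlmann \cite{KLU}. For Einstein's equations a basic obstacle is that the sources must respect the conservation law. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} overcome it with scalar fields, four of which must have independent differentials near the observer. This excludes spatially homogeneous backgrounds. They recover the conformal class, and also the metric in vacuum regions. Lassas, Uhlmann and Wang \cite{LUW1} recover vacuum space-times with electromagnetic sources. Uhlmann and Wang \cite{UW} recover the isometry class under a microlocal linearization stability condition, for matter fields that solve wave equations. A kinetic inverse problem without gravitational back-reaction is solved in \cite{BKLL}.

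None of these results covers a self-gravitating fluid. Theorem \ref{thm:fluid} applies in particular to the Friedmann--Lema\^{\i}tre universes satisfying \eqref{eos} and to all their globally hyperbolic perturbations. If $\rho>|p|$, the total stress-energy tensor obeys the dominant energy condition throughout the experiment. On the other hand, our theorems do not cover pressureless dust, or matter fields that propagate at the speed of light.

Several ingredients come from earlier work. Data in Fermi coordinates were introduced for this problem in \cite{KLOU}. We test the interaction of three waves against a fourth Gaussian beam as in \cite{FO,FLO}, and we use nearly parallel incoming rays as in \cite{CLOP,UYZ}. Reading the conformal factor from the scaling of an amplitude is an idea of \cite{LUW2,UW}. Geometric optics for gravitational waves in a fluid is studied in \cite{EP}. The coefficient in Lemma \ref{coef} is a case of the tree amplitude for graviton scattering \cite{DeW}; we derive it directly.

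\subsection{Outline of the proof}
We probe the background with gravitational beams. Slow matter cannot resonate with a wave whose frequency covector lies on or near the light cone, so it affects such waves only at lower order. We choose three incoming beams so that their pairwise sums of frequencies also stay near the light cone, wherever the beams happen to cross. To leading order the interaction is then that of the vacuum equations, whatever the matter is. We compute it in closed form and see that it does not vanish.

It follows that the data detect the first crossing point of two rays, through the light that this point would emit. This gives the conformal structure, also in the presence of caustics. Under a conformal change $g\mapsto\Omega^2g$ the measured amplitude is multiplied by the value of $\Omega^{-2}$ at the crossing point. This gives the metric, and Einstein's equations then give the matter.

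\subsection{Organization of the paper}
Section \ref{sec:multi} derives the linearized equations up to third order, and Section \ref{sec:linear} constructs the beams. Their interaction is computed in Section \ref{sec:inter}. Section \ref{sec:conf} determines the conformal structure, and Section \ref{sec:final} completes the proofs.

\section{Multilinearization}\label{sec:multi}

Write the reduced system as $\mathcal N(\tilde g,\tilde w)=\mathcal S(\tilde g,\tilde w)S$, with \eqref{reduced} as first component and \eqref{matter} as second. Let $P=(P_1,P_2)$, $\mathcal N''$ and $\mathcal N'''$ be the first three derivatives of $\mathcal N$ at the background. Since $\nabla g=0$, formula \eqref{redric} shows that for $U=(h,\dot w)$
\begin{equation}\label{linop}
PU=\Big(-\tfrac12\Box h+R_1U,\ \ A^a\partial_{x^a}\dot w+\mathcal B\,\nabla h+R_2U\Big),\qquad\Box=g^{ab}\nabla_a\nabla_b .
\end{equation}
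Here $\mathcal B$ is a bundle map, and $R_1$, $R_2$ contain no derivatives in $x$. By the energy estimates, there is an $m_0$ such that every smooth $U$ on $\{t\le t_1\}$ with support in $\mathcal K$ satisfies
\begin{equation}\label{energy}
\|U\|_{C^m}\le C_m\|PU\|_{C^{m+m_0}},\qquad \supp U\subset J^+(\supp PU).
\end{equation}
Supports of sections over $\mathcal P$ are always projected to $M$.

The following structure can be read off from \eqref{matter} and \eqref{redric}.
\begin{enumerate}
\item[(N1)] In the first component of $\mathcal N''$ and $\mathcal N'''$, each term has either two derivatives in $x$ or none. The terms with two derivatives involve only the metric perturbations, and have the same form as on Minkowski space.
\item[(N2)] In the second component, each term has at most one derivative in $x$.
\end{enumerate}

Let $S=\epsilon_1S_1+\epsilon_2S_2+\epsilon_3S_3$, where the $S_j$ are admissible and supported in compact subsets $K_j$ of one box. Assume that
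\begin{equation}\label{indep}
K_i\cap J^+(K_j)=\emptyset\qquad\text{for } i\ne j .
\end{equation}
For $\emptyset\ne I\subset\{1,2,3\}$, let $U_I=(h_I,\dot w_I)$ be the derivative of the solution at $\epsilon=0$, taken once in each $\epsilon_i$ with $i\in I$. It is supported in $\bigcup_{i\in I}J^+(K_i)$, so it vanishes near $K_j$ when $j\notin I$. Therefore the derivatives of $\mathcal S$ do not contribute, and
\begin{align}
PU_j&=(S_j,\,C'\dv S_j),\label{first}\\
PU_{ij}&=-\mathcal N''(U_i,U_j),\label{second}\\
PU_{123}&=-G,\qquad G=\mathcal N'''(U_1,U_2,U_3)+\sum\mathcal N''(U_l,U_{ij}).\label{third}
\end{align}
Here and below, such sums run over the three splittings $\{1,2,3\}=\{i,j\}\cup\{l\}$. Since $U_I$ is multilinear in $(S_i)_{i\in I}$, we can allow complex sources. The pairing $\langle\cdot,\cdot\rangle$ induced by $g$ is extended bilinearly.

\section{Microlocal analysis of linear waves}\label{sec:linear}

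\subsection{Preliminaries}
A family of smooth sections depending on $\lambda\ge1$ is \emph{polynomially bounded} if each of its $C^m$ norms on compact sets grows at most like a power of $\lambda$. It is \emph{negligible} if these norms are $O(\lambda^{-N})$ for all $N$. A \emph{state} of order $n$ with phase $\phi$, where $\operatorname{Im}\phi\ge0$, is a family
\[
\lambda^{n}e^{\ii\lambda\phi}\ba,\qquad \ba\sim\ba_0+\lambda^{-1}\ba_1+\cdots .
\]

Let $\gamma$ be a null geodesic and $\xi=\dot\gamma^\flat$. We allow either time orientation of the parameter; the words ``before'' and ``after'' refer to time. Near any compact arc of $\gamma$ there is a smooth complex phase $\phi$ such that
\[
\phi=0\ \text{ and }\ \dd\phi=\xi\ \text{ on }\gamma,\qquad\operatorname{Im}\phi\ge c\operatorname{dist}(\cdot,\gamma)^2,
\]
and $\langle\dd\phi,\dd\phi\rangle$ vanishes to infinite order on $\gamma$ \cite{Ral}. Its Taylor coefficients solve ordinary differential equations along $\gamma$, and a phase given near one point of $\gamma$ extends along the arc. A state with this phase is negligible if its amplitudes vanish to infinite order on $\gamma$. Put
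\[
\mathcal T=\nabla_{\grad\phi}+\tfrac12\Box\phi .
\]
An equation $\mathcal T\ba=\mathbf f$ can be solved to infinite order on $\gamma$, since the Taylor coefficients of $\ba$ again satisfy linear ordinary differential equations.

The \emph{screen} of a null covector $\xi$ is the Euclidean plane $\ker\xi/\mathbb R\xi^\sharp$. A \emph{polarization} is a trace-free symmetric bilinear form on the screen. A symmetric tensor $\be$ is \emph{TT} if $\be(\xi^\sharp,\cdot)=0$ and $\tr\be=0$. Such a tensor induces a polarization $[\be]$. Two symmetric tensors that agree on $\ker\xi$ differ by a tensor $\xi\odot X=\frac12(\xi\otimes X+X\otimes\xi)$. Parallel transport along $\gamma$ preserves TT tensors and induces a transport of polarizations.

\subsection{Construction of gravitational beams}
Fix $x\in\gamma\cap V$, a polarization at $x$, and a small compact neighborhood $K\subset V$ of $x$. Let $\alpha$ be the solution of $\mathcal T\alpha=0$ on $\gamma$ with $\alpha(x)=1$. It never vanishes. Below, $\be$ denotes a parallel TT tensor along $\gamma$ that induces the given polarization at $x$.

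\begin{lemma}\label{beams}
There are states $S$ and $F$ of order $1$ with phase $\phi$, supported in $K$ and depending only on $g|_K$, $\phi|_K$ and the polarization, with the following properties.
\begin{enumerate}
\item[(a)] $S(\partial_s,\cdot)=0$ and $\tr S=0$. The solution $U$ of \eqref{first} with source $S$ is, up to a negligible error, a state of order $0$ supported near the part of $\gamma$ in and after $K$. After $K$, the leading amplitude of its metric component on $\gamma$ is $\alpha\be$.
\item[(b)] $\dv F$ is negligible. There is a state $Y=(Y',Y'')$, supported near the part of $\gamma$ in and before $K$, such that $P^tY-(F,0)$ is negligible on $\mathcal K$. Here $P^t$ is the formal transpose, $Y'$ has order $0$, and $Y''$ has order $-1$. Before $K$, the leading amplitude of $Y'$ on $\gamma$ is $\alpha\be$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along $\gamma$ near $x$, let $\be^\perp$ be the TT tensor that annihilates $\partial_s$ and induces the transported polarization. On $\gamma$ put $\bs=-\ii\chi\alpha\be^\perp$, where $\chi$ is a bump function supported in the interior of $K$. Near $x$ the complex plane orthogonal to $\partial_s$ and $\grad\phi$ is nondegenerate. So we can extend $\bs$ to a symmetric tensor supported in $K$ with
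\[
\bs(\partial_s,\cdot)=\bs(\grad\phi,\cdot)=0,\qquad\tr\bs=0.
\]

(a) Take $S=\lambda e^{\ii\lambda\phi}\bs$. Then $\dv S=\lambda e^{\ii\lambda\phi}\dv\bs$. By \eqref{linop},
\begin{multline*}
e^{-\ii\lambda\phi}P\big(e^{\ii\lambda\phi}(\ba,\bb)\big)
=\Big(\tfrac12\lambda^2\langle\dd\phi,\dd\phi\rangle\ba-\ii\lambda\mathcal T\ba+P_1(\ba,\bb),\\
\ii\lambda\big(A(\dd\phi)\bb+\mathcal B(\dd\phi\otimes\ba)\big)+P_2(\ba,\bb)\Big).
\end{multline*}
The first component requires
\[
-\ii\mathcal T\ba_0=\bs,\qquad \ii\mathcal T\ba_{m+1}=P_1(\ba_m,\bb_m).
\]
We solve these equations to infinite order on $\gamma$, with zero data before $K$. By (M1), $A(\dd\phi)$ is invertible near $\gamma$. So the second component determines $\bb_m$ algebraically from $\ba_m$ and the earlier amplitudes. After cutting off near $\gamma$ and summing asymptotically, \eqref{energy} shows that the resulting state differs from $U$ by a negligible family.

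On $\gamma$ we have $\nabla_{\dot\gamma}(\ba_0/\alpha)=\chi\be^\perp$. Thus $\ba_0/\alpha$ is TT, and it is parallel after $K$. It induces the required polarization if $\chi$ has integral $\pm1$, with the sign fixed by the orientation of $\gamma$.

(b) Take $F=\lambda e^{\ii\lambda\phi}\mathbf f$ with $\mathbf f_0=-\bs$. The map $\mathbf f\mapsto\mathbf f(\grad\phi,\cdot)$ from symmetric tensors to covectors is surjective. So we can solve $\ii\,\mathbf f_{m+1}(\grad\phi,\cdot)=-\dv\mathbf f_m$ successively with supports in $K$, and then $\dv F$ is negligible.

In $P^t$ the term $\mathcal B$ moves to the first component, where it acts on $Y''$. The second component is
\[
-\ii\lambda A(\dd\phi)\bb+(P^t)_2(\ba,\bb).
\]
It gives $\bb_0=0$ and determines $\bb_{m+1}$ from $(\ba_m,\bb_m)$. The first component then gives $-\ii\mathcal T\ba_0=\mathbf f_0$, and transport equations for the later $\ba_m$. We solve them with zero data after $K$ and conclude as in (a).
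\end{proof}

\section{Nonlinear interactions of gravitational beams}\label{sec:inter}

\subsection{The interaction coefficient}\label{sec:coef}
Let $\eta$ be a Minkowski metric on $\mathbb R^4$. Let $\xi_1,\dots,\xi_4$ be nonzero null covectors with sum zero, such that $\xi_1,\xi_2,\xi_3$ are pairwise non-parallel. Put $\xi_I=\sum_{i\in I}\xi_i$ and $\epsilon_I=\prod_{i\in I}\epsilon_i$, and compute modulo $\epsilon_1^2,\epsilon_2^2,\epsilon_3^2$. A \emph{formal metric} is an expression
\[
\eta+\sum_{\emptyset\ne I\subset\{1,2,3\}}\epsilon_I\,\be_I\,e^{\ii\xi_I\cdot x}
\]
with constant symmetric tensors $\be_I$. For a tensor built from it, the subscript $I$ denotes the coefficient of $\epsilon_Ie^{\ii\xi_I\cdot x}$.

Let $\be_j$ be TT with respect to $\xi_j$, for $j=1,\dots,4$, and form $\hRic$ relative to $\eta$. The dependence of $\hRic_I$ on $\be_I$ is through the term $\frac12\langle\xi_I,\xi_I\rangle\be_I$. The covectors $\xi_{ij}$ are not null, so there are unique $\be_{ij}$ with $\hRic_{ij}=0$. The covector $\xi_{123}=-\xi_4$ is null, so $\hRic_{123}$ does not depend on $\be_{123}$. With this choice of $\be_{ij}$, define
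\[
\mathcal A=\langle\hRic_{123},\be_4\rangle .
\]

The covectors $\xi_1,\xi_2,\xi_3$ span a three-dimensional Lorentzian subspace. Let $\nu$ be a unit covector orthogonal to it. The tensor $4\nu\otimes\nu-2\eta$ induces a polarization on the screen of each $\xi_j$, which we call the \emph{planar polarization}.

\begin{lemma}\label{coef}
The number $\mathcal A$ depends on the $\be_j$ only through the polarizations $[\be_j]$. If all four polarizations are planar, then, with $m_l=\langle\xi_i,\xi_j\rangle$ for $\{i,j,l\}=\{1,2,3\}$,
\[
\mathcal A=16\,\frac{m_1^2m_2^2+m_2^2m_3^2+m_3^2m_1^2}{m_1m_2m_3}\ne0 .
\]
If $\eta$ and all the $\be_j$ are multiplied by a constant $\Omega^2$, then $\mathcal A$ is multiplied by $\Omega^{-2}$.
\end{lemma}
\begin{proof}
Call a formal metric \emph{vacuum} if $\Ric_I=0$ for $|I|\le2$. The linearized Ricci operator at frequency $\xi$ is
\begin{equation}\label{linric}
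\be\mapsto\tfrac12\langle\xi,\xi\rangle\be-\xi\odot\big(\be(\xi^\sharp,\cdot)-\tfrac12(\tr\be)\xi\big).
\end{equation}

We first show that the formal metric defining $\mathcal A$ is vacuum. We have $H_j=0$ and $\Ric_j=0$, and therefore $\Ric_{ij}=\ii\,\xi_{ij}\odot H_{ij}$. The Bianchi identity gives $\langle\xi_{ij},\xi_{ij}\rangle H_{ij}=0$, so $H_{ij}=0$ and $\Ric_{ij}=0$. It follows that $\Ric_{123}-\hRic_{123}$ has the form $\xi_4\odot X$. Since $\be_4$ is TT,
\begin{equation}\label{invariantA}
\mathcal A=\langle\Ric_{123},\be_4\rangle .
\end{equation}

Next, take two vacuum formal metrics whose coefficients $\be_j$, $j\le3$, differ by tensors $\xi_j\odot X_j$. We claim that they give the same value in \eqref{invariantA}. Pull-back by a formal diffeomorphism
\[
x\mapsto x+\sum_I\epsilon_IX_Ie^{\ii\xi_I\cdot x}
\]
preserves the class of vacuum formal metrics and does not change $\Ric_{123}$. Using such a pull-back, we may assume that the $\be_j$ agree. The difference of the two tensors $\be_{ij}$ then lies in the kernel of \eqref{linric} at a non-null frequency. Hence it has the form $\xi_{ij}\odot X$, and a second pull-back removes it. The remaining difference in $\be_{123}$ changes $\Ric_{123}$ by a tensor $\xi_4\odot X$, again by \eqref{linric}. This proves the claim.

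Finally, $\langle\Ric_{123},\be_4\rangle=\langle\Ein_{123},\be_4\rangle$, and $\Ein_{123}(\xi_4^\sharp,\cdot)=0$ by the Bianchi identity. So $\mathcal A$ depends only on $[\be_4]$ as well.

For the planar polarizations, choose coordinates with $\nu=\dd x^3$ and $\eta=\eta'+(\dd x^3)^2$. Consider
\[
e^{-2\psi}\mathsf g+e^{2\psi}(\dd x^3)^2,
\]
where the function $\psi$ and the $(1+2)$-dimensional metric $\mathsf g$ do not depend on $x^3$. The formulas for warped products and conformal changes give its Ricci tensor as
\[
\Ric(\mathsf g)-2\,\dd\psi\otimes\dd\psi+(\Box_{\mathsf g}\psi)\big(\mathsf g-e^{4\psi}(\dd x^3)^2\big).
\]
Take
\[
\psi=\sum_{j=1}^3\epsilon_je^{\ii\xi_j\cdot x},\qquad
\mathsf g=\eta'+\sum_{i<j}\epsilon_i\epsilon_j\,\mathsf g_{ij}\,e^{\ii\xi_{ij}\cdot x},\qquad
\mathsf g_{ij}=-4\,\frac{\xi_i\odot\xi_j}{\langle\xi_i,\xi_j\rangle}.
\]
The first order coefficients of the resulting formal metric are $4\nu\otimes\nu-2\eta$. We have $\mathsf g_{ij}(\xi_{ij}^\sharp,\cdot)=\frac12(\tr\mathsf g_{ij})\xi_{ij}$, and products of two second order terms vanish. Hence the coordinates are harmonic for $\mathsf g$, and \eqref{linric} gives $\Ric(\mathsf g)=2\,\dd\psi\otimes\dd\psi$. Moreover $\Box_{\mathsf g}\psi$ has only a third order term, with coefficient
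\[
\kappa=\sum\mathsf g_{ij}(\xi_l^\sharp,\xi_l^\sharp)=-4\sum\frac{m_im_j}{m_l}.
\]
So the formal metric is vacuum, and $\Ric_{123}=\kappa(\eta-2\nu\otimes\nu)$. Since $\tr\be_4=0$ and $\be_4(\nu^\sharp,\nu^\sharp)=2$, we get $\mathcal A=-4\kappa$. This is the stated formula, and the $m_l$ are real and nonzero.

For the last assertion, the Ricci tensor is unchanged when the formal metric is multiplied by $\Omega^2$. The tensor $\be_4$ contributes a factor $\Omega^2$, and the pairing contributes $\Omega^{-4}$.
\end{proof}

\subsection{Nonlinear interaction of two waves}
\begin{definition}
A \emph{probe} is a quadruple of nonzero null covectors $(x_j,\zeta_j)$ over $V$, $j=1,\dots,4$, such that $x_1,x_2,x_3$ are distinct points of one box with the same coordinate $s$. For $j\le3$, let $\gamma_j$ be the future half-geodesic from $x_j$ tangent to $\zeta_j^\sharp$. Let $\gamma_4$ be the past half-geodesic from $x_4$ tangent to $\zeta_4^\sharp$. Let $\xi_j$ be the parallel transport of $\zeta_j$ along $\gamma_j$. The probe is \emph{regular} if
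\begin{enumerate}
\item[(R1)] $x_4\notin\gamma_1\cup\gamma_2\cup\gamma_3$;
\item[(R2)] $A(\xi_i+\xi_j)$ is invertible over every point of $\gamma_i\cap\gamma_j\cap\mathcal K$, for $i<j\le3$.
\end{enumerate}
Its \emph{resonant set} $Z$ consists of the points of $\gamma_1\cap\dots\cap\gamma_4$ at which $\xi_1+\dots+\xi_4=0$.
\end{definition}

Boxes are causally convex and $\dd s$ is time-like, so $x_1,x_2,x_3$ are causally unrelated. Hence $\gamma_1,\gamma_2,\gamma_3$ lie on different geodesics. Two of them are never tangent, and they meet at finitely many points of $\mathcal K$.

Fix a regular probe, and a phase $\phi_j$ and a polarization at each $x_j$. Choose neighborhoods $K_j$ of $x_j$ so small that \eqref{indep} holds. By (R1), we may also assume that $K_4$ lies in an open coordinate ball $O\Subset V$ whose closure is disjoint from $K_j\cup\gamma_j$ for $j\le3$. Let $S_1,S_2,S_3$ be the sources from Lemma \ref{beams}(a). Let $F$ and $Y$ be given by Lemma \ref{beams}(b) at $x_4$. Denote the leading amplitudes by $\alpha_j\be_j$.

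\begin{lemma}\label{two}
Up to a negligible error, $U_{ij}$ is a state of order $0$ with phase $\phi_i+\phi_j$, supported near $\gamma_i\cap\gamma_j$. At a point $z$ of this intersection the leading amplitude of $h_{ij}$ is $\alpha_i\alpha_j\be_{ij}$, where $\be_{ij}$ is defined as in Section \ref{sec:coef} with $\eta=g(z)$. In particular, $U_j$ and $U_{ij}$ are negligible on $O$.
\end{lemma}
\begin{proof}
By (N1) and (N2), the two components of the right side of \eqref{second} are states of orders $2$ and $1$ with phase $\phi=\phi_i+\phi_j$. They are negligible away from $\gamma_i\cap\gamma_j$, and by \eqref{indep} this set does not meet $K_i\cup K_j$.

Near each of its points, $\langle\dd\phi,\dd\phi\rangle\ne0$, and $A(\dd\phi)$ is invertible by (R2). The expansion of $P$ in the proof of Lemma \ref{beams} is therefore triangular and invertible. At each step the first component determines $\ba_m$ algebraically, and the second then determines $\bb_m$. This yields an approximate solution of order $0$, and \eqref{energy} shows that the error is negligible. By (N1), the equation for $\ba_0$ at $z$ is $\hRic_{ij}=0$, multiplied by $\alpha_i\alpha_j$.
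\end{proof}

\subsection{Nonlinear interaction of three waves}
Put
\[
\mathcal I(\lambda)=\int\langle h_{123},F\rangle\,\dd V_g,\qquad \varphi=\phi_1+\phi_2+\phi_3+\phi_4 .
\]

\begin{proposition}\label{three}
For a regular probe,
\begin{equation}\label{limit}
\lim_{\lambda\to\infty}\mathcal I(\lambda)=-(2\pi)^2\sum_{z\in Z}\frac{|\det g|^{1/2}}{\det(\varphi''/\ii)^{1/2}}\;\alpha_1\alpha_2\alpha_3\alpha_4\,\mathcal A\,\bigg|_z .
\end{equation}
The determinants are taken in any coordinates at $z$, and $\mathcal A$ is formed from $g(z)$, $\xi_j(z)$ and $\be_j(z)$. The factor multiplying $\mathcal A$ is nonzero.
\end{proposition}
\begin{proof}
By \eqref{energy}, $U_{123}$ is polynomially bounded. It is supported in $\mathcal K$, and $Y$ vanishes near $t=t_1$. So integration by parts and \eqref{third} give
\[
\mathcal I(\lambda)=-\int\langle G,Y\rangle+O(\lambda^{-\infty}),
\]
where the second components are also integrated over the fibers.

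By Lemmas \ref{beams} and \ref{two} and by (N1) and (N2), the components of $G$ are states of orders $2$ and $1$ with phase $\phi_1+\phi_2+\phi_3$, up to negligible errors. Since $Y''$ has order $-1$, the second components contribute an integrand of order $0$. Hence the whole integrand is a state of order $2$ with phase $\varphi$, and its leading term comes from the two-derivative terms of $\hRic$.

The integrand is negligible away from the finite set $\gamma_1\cap\dots\cap\gamma_4$. At a point $z$ of this set we have $\varphi(z)=0$ and $\dd\varphi(z)=\sum\xi_j$. The Hessian of $\operatorname{Im}\varphi$ at $z$ is positive definite, because $\gamma_1$ and $\gamma_2$ are not tangent. If $z\notin Z$, a neighborhood of $z$ contributes $O(\lambda^{-\infty})$ by non-stationary phase \cite[Theorem 7.7.1]{Hor}. If $z\in Z$, the leading amplitude at $z$ is $\alpha_1\alpha_2\alpha_3\alpha_4\mathcal A$, by (N1) and Lemma \ref{two}. Stationary phase in four variables \cite[Theorem 7.7.5]{Hor} supplies the factor $\lambda^{-2}(2\pi)^2\det(\varphi''/\ii)^{-1/2}$.
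\end{proof}

\subsection{Observation in Fermi coordinates}
From now on we have two backgrounds with $L_V^{(1)}=L_V^{(2)}$. A probe is an object over $V$, so it makes sense for both. If it is regular for both, we choose the same phases near the points $x_j$, the same polarizations, and the same sets $K_j$ and $O$. By Lemma \ref{beams}, the tensors $S_j$ and $F$ are then the same too.

\begin{proposition}\label{equal}
If a probe is regular for both backgrounds, the right side of \eqref{limit} is the same for both. In particular, if one of the sets $Z^{(1)}$, $Z^{(2)}$ consists of a single point, the other is nonempty.
\end{proposition}
\begin{proof}
For real sources and small $\epsilon$, the equality of the data gives
\[
\tilde g^{(1)}_\epsilon=\psi_\epsilon^*\tilde g^{(2)}_\epsilon\quad\text{near }\overline O,\qquad \psi_\epsilon=\tilde\Psi^{(2)}_\epsilon\circ(\tilde\Psi^{(1)}_\epsilon)^{-1},\qquad\psi_0=\mathrm{Id}.
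\]
Let $\psi_I$ be the mixed derivatives of $\psi_\epsilon$ at $\epsilon=0$, taken in coordinates and viewed as vector fields. Differentiation gives
\begin{equation}\label{gauge}
h^{(1)}_I-h^{(2)}_I=\mathcal L_{\psi_I}g+\mathcal R_I .
\end{equation}
Here $\mathcal R_I$ is a polynomial, with fixed smooth coefficients, in the derivatives of $\psi_J$ and $h_J^{(2)}$ for $J\subsetneq I$. Every term is multilinear in the sources, so \eqref{gauge} holds for our complex sources. The $\psi_I$ are polynomially bounded. Indeed, the $\epsilon$-derivatives of the Fermi charts solve linear ordinary differential equations, whose right sides are built from the $h_J$ and from lower derivatives of the charts.

Call a family on $O$ \emph{non-oscillating} if, for a single $N$, all its $C^m$ norms are $O(\lambda^N)$. Such families are closed under products and differentiation. For any vector field $X$, the second derivatives of $X$ are linear combinations of $X$, its first derivatives, and $\nabla\mathcal L_Xg$. This is the usual prolongation of the Killing equation. Hence, if $X$ is polynomially bounded and $\mathcal L_Xg$ is non-oscillating, induction on the number of derivatives shows that $X$ is non-oscillating.

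By Lemma \ref{two}, $h_I^{(k)}$ is negligible on $O$ for $|I|\le2$. So \eqref{gauge} shows, in turn, that $\psi_j$, $\mathcal R_{ij}$, $\psi_{ij}$ and $\mathcal R_{123}$ are non-oscillating. Pairing \eqref{gauge} with $F$, we obtain
\[
\mathcal I^{(1)}-\mathcal I^{(2)}=-2\int(\dv F)(\psi_{123})\,\dd V_g+\int\langle\mathcal R_{123},F\rangle\,\dd V_g .
\]
The first integral is $O(\lambda^{-\infty})$ by Lemma \ref{beams}(b). The second is $O(\lambda^{-\infty})$ by non-stationary phase, since $\dd\phi_4\ne0$. This proves the first assertion.

If $Z^{(k)}=\{z\}$, choose the polarizations at the $x_j$ so that their transports to $z$ are planar. By Lemma \ref{coef}, the limit \eqref{limit} is then nonzero. So the sum for the other background is not empty.
\end{proof}

\section{Determination of the conformal structure}\label{chconf}\label{sec:conf}

We use the following facts about globally hyperbolic space-times \cite[Chapters 10 and 14]{ON}. The relation $\le$ is closed. Causal geodesics are embedded and leave every compact set. Each $x\in\partial J^+(q)\setminus\{q\}$ is joined to $q$ by a null geodesic in $\partial J^+(q)$. The endpoints of a causal curve are chronologically related if the curve has a corner, or if it is a null geodesic continued beyond a point conjugate to its initial point.

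Let $q\in J(z_-,z_+)$. By \eqref{tube}, each curve $\mu_\by$ meets $\partial J^+(q)$ exactly once, at a parameter $f_\by(q)\in(0,\ell)$. The relation $x\in\partial J^+(q)$ is closed, so $f_\by(q)$ is continuous in $(q,\by)$. The earliest light observation set
\[
\mathcal E(q)=V\cap\partial J^+(q)
\]
is the graph of $\by\mapsto f_\by(q)$. In particular, no nonempty open piece of it is covered by finitely many geodesics.

Let $N$ be the union of the diamonds $I(\mu(s'),\mu(s''))$ with $s_-\le s'<s''\le s_+$ and $s''-s'\le2\delta$. It is an open neighborhood of $\mu((s_-,s_+))$, covered by boxes and contained in both $D^{(1)}$ and $D^{(2)}$.

\subsection{Probes with nearly parallel rays}
Consider nonzero null covectors
\begin{equation}\label{seq}
(x^n,\zeta^n)\to(x_*,\zeta_*),\qquad x_*\in N,\qquad x^n\ne x_*,\qquad s(x^n)=s(x_*).
\end{equation}
In either background, let $\gamma$ and $\gamma^n$ be the future half-geodesics determined by $(x_*,\zeta_*)$ and $(x^n,\zeta^n)$. If they meet, they have a first common point, since their intersection is closed and discrete.

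\begin{lemma}\label{probes}
Suppose that in background $k$ the rays $\gamma$, $\gamma^n$ have first common points $q_n$, and that $q_n\to q\in D^{(k)}$ with $q\ne x_*$. Let $W\subset V$ be an open set that meets $\mathcal E^{(k)}(q)$. For all large $n$ there is a probe, regular for both backgrounds, such that
\[
x_1,x_2,x_3\in N,\qquad x_4\in W,\qquad\gamma_1\subset\gamma,\qquad\gamma_2\subset\gamma^n,\qquad Z^{(k)}=\{q_n\}.
\]
Consequently, for large $n$, the rays $\gamma$, $\gamma^n$ of the other background have a common point in $J^-(W)$.
\end{lemma}
\begin{proof}
We work in background $k$ unless stated otherwise. Choose a point $x=\mu_\by(f_\by(q))\in W$ that does not lie on the maximal geodesic determined by $(x_*,\zeta_*)$ in either background. Put $x_4=\mu_\by(f_\by(q_n))$, so that $x_4\to x$. Join $q_n$ to $x_4$ by a null geodesic.

Let $\theta_1,\theta_2,\theta_4$ be the null covectors at $q_n$ tangent to $\gamma$, to $\gamma^n$ and to this geodesic. Normalize them to have time component $1$ in an orthonormal frame near $q$. Then $\theta_1\ne\theta_2$, and both converge to the same covector. The covector $\theta_4$ stays away from this limit, since otherwise $x$ would lie on $\gamma$.

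The normalized null covectors in the span of $\theta_1,\theta_2,\theta_4$ form a Euclidean circle, whose radius is at most $1$ and is bounded below. Choose the angle on this circle so that $\theta_1,\theta_2,\theta_4$ have angles $-\varsigma,\varsigma,\vartheta$, where $\varsigma\to0$. Then $\vartheta$ stays away from $2\pi\mathbb Z$. Let $\theta_3$ be the point with angle $0$. We have $\theta_4=\kappa_1\theta_1+\kappa_2\theta_2+\kappa_3\theta_3$, where
\[
\kappa_1+\kappa_2=\frac{1-\cos\vartheta}{1-\cos\varsigma},\qquad \kappa_2-\kappa_1=\frac{\sin\vartheta}{\sin\varsigma},\qquad\kappa_3=1-\kappa_1-\kappa_2 .
\]
Therefore
\begin{equation}\label{ratio}
\kappa_1:\kappa_2:\kappa_3\ \longrightarrow\ 1:1:-2 .
\end{equation}

The past geodesics from $(q_n,\theta_j)$, $j\le3$, are distinct and converge to the geodesic containing $\gamma$. Near $x_*$ they cross the level sets of $s$ transversally, and they cross all but finitely many of these level sets at three distinct points. Choose such levels $s_n\ge s(x_*)$ with $s_n\to s(x_*)$, and let $x_1,x_2,x_3$ be the crossing points. They converge to $x_*$, and they precede $q_n$ because $q\ne x_*$. Let $\zeta_j$ be the transport of $\kappa_j\theta_j$ to $x_j$ for $j\le3$, and let $\zeta_4$ be the transport of $-\theta_4$ to $x_4$. This defines a probe with $q_n\in Z^{(k)}$.

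The three covectors $\zeta_j/\kappa_j$ converge to the same multiple of $\zeta_*$. So, in \emph{either} background, the rays $\gamma_1,\gamma_2,\gamma_3$ converge to $\gamma$ over $\mathcal K$. As $x\notin\gamma$, condition (R1) holds for large $n$.

Suppose that (R2) fails in one of the backgrounds, along a subsequence, at points $z_n\in\gamma_i\cap\gamma_j\cap\mathcal K$. We may assume that $z_n\to z\in\gamma$. Since $\gamma$ is embedded, $\xi_i/\kappa_i$ and $\xi_j/\kappa_j$ at $z_n$ converge to the same nonzero null covector $\xi_*$ at $z$. By \eqref{ratio},
\[
\frac{\xi_i+\xi_j}{\kappa_i+\kappa_j}\to\xi_* .
\]
But $A(\xi_*)$ is definite on the compact fiber over $z$, by (M1). This is a contradiction, so the probe is regular for both backgrounds when $n$ is large.

Let $z\in Z^{(k)}$ with $z\ne q_n$. It is a common point of $\gamma$ and $\gamma^n$, so it comes after $q_n$. Follow $\gamma$ from $q_n$ to $z$, and then $\gamma_4$ from $z$ to $x_4$. This curve has a corner, because $x_4\notin\gamma$. Hence $q_n\ll x_4$, which contradicts the choice of $x_4$. Thus $Z^{(k)}=\{q_n\}$.

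By Proposition \ref{equal}, the resonant set of the other background is nonempty. Its points lie on $\gamma\cap\gamma^n\cap J^-(x_4)$.
\end{proof}

\subsection{The earliest light observation sets}
For $q\in D$ let $f^-(q)=\max\{s:\mu(s)\le q\}$. Then $s_-<f^-(q)\le f_0(q)<s_+$.

\begin{proposition}\label{sets}
For every $q\in D^{(1)}$ there is a point $q'\in D^{(2)}$ such that
\[
\mathcal E^{(2)}(q')=\mathcal E^{(1)}(q),\qquad \mu(f^-(q))\le q'\le\mu(f_0(q)).
\]
If $q\in N$, we can take $q'=q$. The same holds with the backgrounds interchanged.
\end{proposition}
\begin{proof}
We first choose a point $x_*\in N$ in the interior of a null geodesic that lies in $\partial J^-(q)$ and ends at $q$. If $q\notin N$, we use a null geodesic from $\mu(f^-(q))$ to $q$, and take $x_*$ near its initial point. If $q\in N$, we use a short null segment in $N$. Let $\gamma$ be the ray from $x_*$ along this geodesic.

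Take other past null geodesics from $q$ whose directions converge to that of $\gamma$. They cross the level set of $s$ through $x_*$ at points $x^n\to x_*$. None of them meets $\gamma$ at $x_*$ or between $x_*$ and $q$. Otherwise a curve with a corner would join a point of $\partial J^-(q)$ to $q$. So we have a sequence \eqref{seq} for which $q$ is the first common point of $\gamma$ and $\gamma^n$ in background $1$.

By Lemma \ref{probes}, the rays of background $2$ also meet for large $n$. Their first common points $q_n'$ lie in the compact set $\gamma\cap J^-(\overline V)$, so we may assume that $q_n'\to q'$. Apply the lemma with shrinking neighborhoods $W$ of a point $x\in\mathcal E^{(1)}(q)$. Since $\le$ is closed, we get $q'\le x$ in background $2$. Thus
\[
x_*\le q'\le\mu(f_0^{(1)}(q)),\qquad q'\in D^{(2)},\qquad f^{(2)}_\by(q')\le f^{(1)}_\by(q)\quad\text{for all }\by .
\]

In a small causally convex neighborhood of $x_*$, the rays are the same for both backgrounds and do not meet. So $q'\ne x_*$, and Lemma \ref{probes} applies with $k=2$ to the same sequence of rays. It gives $q\le x$ for every $x\in\mathcal E^{(2)}(q')$, that is, $f^{(1)}_\by(q)\le f^{(2)}_\by(q')$. Hence the two sets are equal.

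If $q\in N$, the segments ending at $q$ lie in $N$, so $q_n'=q$. In that case the lower bound for $q'$ holds by the definition of $f^-$. If $q\notin N$, it follows from $\mu(f^-(q))\le x_*$.
\end{proof}

The next step is a version of \cite[Theorem 1.2]{KLU}. We include a proof adapted to our setting.

\begin{proposition}\label{conformal}
There is a diffeomorphism $\Phi:D^{(1)}\to D^{(2)}$ and a smooth function $\Omega>0$ such that $\Phi^*g^{(2)}=\Omega^2g^{(1)}$, with $\Phi=\mathrm{Id}$ and $\Omega=1$ on $N$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be an open null geodesic segment contained in $\mathcal E(q)$, and let $x\in\Gamma$. Then $x\ne q$, because $\Gamma$ contains earlier points of $J^+(q)$. A null geodesic from $q$ to $x$, continued along $\Gamma$, cannot have a corner. So $q$ lies on the past extension of $\Gamma$, this extension is the only null geodesic from $q$ to $x$, and $x$ is not conjugate to $q$ along it. Every point of $\mathcal E(q)\setminus\{q\}$ is the endpoint of such a segment. In particular, these segments do not all lie on one geodesic.

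Suppose that $\mathcal E(q)=\mathcal E(\hat q)$ for two different points of $D$. Then both points lie on the past extensions of two segments $\Gamma_1,\Gamma_2$ belonging to different geodesics. Say $q\le\hat q$. Going from $q$ to $\hat q$ along the second geodesic, and then along the first, we find $\Gamma_1\subset I^+(q)$. This is impossible, so $\mathcal E$ is injective on $D$.

Proposition \ref{sets} now defines a bijection $\Phi:q\mapsto q'$ with
\begin{equation}\label{arrival}
f^{(2)}_\by\circ\Phi=f^{(1)}_\by,
\end{equation}
and $\Phi=\mathrm{Id}$ on $N$. If $q_n\to q$ in $D^{(1)}$, the bounds in Proposition \ref{sets} keep $\Phi(q_n)$ in a compact subset of $D^{(2)}$. By \eqref{arrival} and injectivity, the only limit point is $\Phi(q)$. So $\Phi$ is continuous, and by symmetry so is $\Phi^{-1}$.

Fix $q$ and a point $x=\mu_{\by_0}(f_{\by_0}(q))$ on a segment $\Gamma$ as above. Since $x$ is not conjugate to $q$, the equation $\exp_{\hat q}X=\hat x$ has a smooth local solution $X(\hat q,\hat x)$ near $(q,x)$, corresponding to the null geodesic from $q$ to $x$. That geodesic is unique. So if $(\hat q,\hat x)$ is near $(q,x)$ and $\hat x\in\partial J^+(\hat q)$, the null geodesic joining them is the one given by $X$, and
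\[
\Sigma(\hat q,\hat x):=\tfrac12g(X,X)=0 .
\]
We have $\dd_{\hat q}\Sigma=-X^\flat$. At $(q,x)$ the covector $\dd_{\hat x}\Sigma$ is null and nonzero, so it does not annihilate $\partial_s$. By the implicit function theorem, $f_\by(\hat q)$ is smooth near $(q,\by_0)$, and $\dd f_\by(q)$ is a nonzero multiple of the null covector $X^\flat$. The map $\by\mapsto X(q,\mu_\by(f_\by(q)))$ is an immersion between three-dimensional manifolds. Hence the directions of the covectors $\dd f_\by(q)$, for $\by$ near $\by_0$, fill an open set of null directions.

The segment $\Gamma$ also lies in $\mathcal E^{(2)}(\Phi(q))$, so the same conclusions hold at $\Phi(q)$ with the same $\by_0$. Choose four values of $\by$ near $\by_0$ for which the functions $f^{(2)}_\by$ are coordinates at $\Phi(q)$. Then \eqref{arrival} shows that $\Phi$ is smooth near $q$. By symmetry, $\Phi$ is a diffeomorphism.

Finally, by \eqref{arrival}, the quadratic form $(\Phi^*g^{(2)})^{-1}$ vanishes on an open subset of the null cone of $(g^{(1)})^{-1}$. So the two forms are proportional. The factor is positive because their signatures agree.
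\end{proof}

\section{Recovery of the background solution}\label{sec:final}

\subsection{Recovery of the metric}
\begin{proof}[Proof of Theorem \ref{thm:matter}]
Use $\Phi$ to identify $D^{(2)}$ with $D=D^{(1)}$. Then $g^{(2)}=\Omega^2g^{(1)}$ on $D$, and $\Omega=1$ on $N$. The time orientations agree, since $D$ is connected. Fix $q\in D$. We show that $\Omega(q)=1$.

Take the sequence of rays constructed in the proof of Proposition \ref{sets}, and apply Lemma \ref{probes} with $W=N$. This is allowed because $\mu(f_0(q))\in N$. We obtain a probe with all $x_j\in N$, regular for both backgrounds, with $Z^{(1)}=\{q\}$. Choose the sets $K_j$ inside $N$.

In either background $D$ is causally convex. So a resonant point, and the four segments joining it to the $x_j$, lie in $D$. Null bicharacteristics, as unparametrized curves in the cotangent bundle, are conformally invariant. Hence $Z^{(2)}=\{q\}$, with the same covectors $\xi_j$. The eikonal equation is also conformally invariant, so the phases $\phi_j$ have the same Taylor series along these segments.

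We now compare the factors in \eqref{limit} at $q$.

The volume factor $|\det g|^{1/2}$ is multiplied by $\Omega^4$.

Next, with the operators on the right sides taken in $g^{(1)}$,
\[
\grad^{(2)}\phi=\Omega^{-2}\grad\phi,\qquad
\Box^{(2)}\phi=\Omega^{-2}\big(\Box\phi+2\langle\dd\log\Omega,\dd\phi\rangle\big).
\]
Since $\Omega(x_j)=1$, the transport equation gives $\alpha_j^{(2)}=\Omega^{-1}\alpha_j^{(1)}$.

If $X$ is a vector field along $\gamma_j$ orthogonal to $\dot\gamma_j$, then
\[
\nabla^{(2)}_{\dot\gamma_j}X=\nabla^{(1)}_{\dot\gamma_j}X+(\dot\gamma_j\log\Omega)X+(X\log\Omega)\dot\gamma_j .
\]
So if $X$ is parallel for $g^{(1)}$, then $\Omega^{-1}X$ is parallel for $g^{(2)}$ as a section of the screen. It follows that $[\be_j^{(2)}]=\Omega^2[\be_j^{(1)}]$. By Lemma \ref{coef}, $\mathcal A^{(2)}=\Omega^{-2}\mathcal A^{(1)}$.

Altogether,
\[
\lim_{\lambda\to\infty}\mathcal I^{(2)}(\lambda)=\Omega(q)^{4-4-2}\lim_{\lambda\to\infty}\mathcal I^{(1)}(\lambda).
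\]
Choose the polarizations to be planar at $q$ for $g^{(1)}$. Then the limit on the right is nonzero by Lemma \ref{coef}, and the two limits are equal by Proposition \ref{equal}. Hence $\Omega(q)=1$, and $\Phi$ is an isometry. Since $T^{(k)}=\Ein(g^{(k)})$, we also have $\Phi^*T^{(2)}=T^{(1)}$.
\end{proof}

\subsection{Recovery of the flow}
\begin{proof}[Proof of Theorem \ref{thm:fluid}]
Both fluids obey slow matter laws, so Theorem \ref{thm:matter} gives an isometry $\Phi$ that preserves $T$ and the time orientation. By \eqref{stress}, the endomorphism $T^a{}_b$ has the eigenvalue $-\rho$ on $\mathbb Ru$ and the eigenvalue $p(\rho)$ on $u^\perp$. These eigenvalues are different by \eqref{eos}. So $u$ is the only future-pointing unit time-like eigenvector, and $\Phi$ preserves $u$, $\rho$ and $p(\rho)$. In particular, the two equations of state agree at every density attained in the diamond.
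\end{proof}

\end{document}
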